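\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rounds}{\mathrm{Rounds}}
\newcommand{\BS}{\textnormal{\textsc{BlockSearch}}}
\newcommand{\BP}{\textnormal{\textsc{BestPrefix}}}

\title{Tight Bounds for Parallel Search\\ with an Independence Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

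\begin{abstract}
An independence system is a family of sets that is closed under taking subsets. Finding a maximal member of such a family through an oracle is the abstract form of many greedy and self-reduction procedures. On $n$ elements, the task takes $n$ sequential queries. In the 1980s, Karp, Upfal and Wigderson asked how many rounds it takes when $p$ queries can be made in parallel. For randomized algorithms and polynomial $p$, they proved an upper bound of $O(\sqrt n)$ and a lower bound of $\Omega((n/\log n)^{1/3})$. We close this gap by improving both bounds: for every $2\le p\le 2^n$, the number of rounds is $\Theta\big(n/p+\sqrt{n/\log p}\big)$. In particular, one algorithm uses $O(\sqrt{n/\log n})$ rounds and $O(n)$ queries in expectation, and both figures are optimal. It builds on the block filtering technique that Cervenjak, Gan and Wirth introduced for parallel submodular maximization. Our lower bound holds even for systems that are close to matroids. A variant of it shows that sampling from a distribution on strings of length $n$ takes $\Omega(\sqrt{n/\log n})$ rounds when the counting oracle may have inverse-polynomial relative error.
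\end{abstract}

\section{Introduction}
Many search problems ask for a set that has some hereditary property and cannot be enlarged without losing it. Examples are a basis of a matroid, a maximal independent set of a hypergraph, and a maximal satisfiable subset of a list of constraints. After complementation, they include every problem of finding an inclusion-minimal set that passes a monotone test. In this paper we study the general problem. We are given a ground set $\N$ of $n$ elements and a non-empty family $\I\subseteq 2^{\N}$ of \emph{independent} sets that is closed under taking subsets. The goal is to find a \emph{maximal} independent set. The family is available only through an \emph{independence oracle}, which reports whether a queried set belongs to $\I$.

The problem also expresses the reduction of search to decision. Suppose the solutions of a search problem are sets of equal size, and call a set independent if some solution contains it. Then the oracle solves the decision problem, and the maximal independent sets are the solutions.

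\paragraph{The Sequential Algorithm.}
The obvious algorithm scans $\N$ and keeps an element whenever the current set stays independent. It makes $n$ queries, which is optimal. Each query, however, depends on all the earlier answers.

\paragraph{The Parallel Oracle Model.}
Karp, Upfal and Wigderson~\cite{KUW} asked how far this process can be parallelized. In their model, an algorithm submits up to $p$ queries per \emph{round}, chosen from the answers of earlier rounds. Other computation is free. Let $\Rounds(n,p)$ be the least number of rounds in which a randomized algorithm succeeds with probability at least $2/3$ on every system with $n$ elements.

\paragraph{The Best Known Algorithm.}
The randomized algorithm of~\cite{KUW} makes $O(n)$ queries per round and finishes in $O(\sqrt n)$ expected rounds. It repeatedly adds the longest independent prefix of a random ordering and discards the elements that no longer fit. The same step, under the name \emph{adaptive sequencing}, is now a standard tool in parallel submodular maximization~\cite{BRS,CDK,CGW}.

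\paragraph{Known Lower Bounds.}
The same paper shows that deterministic algorithms need $\Omega(n/\log(np))$ rounds, which is tight for $p\ge n$. For randomized algorithms it proves a lower bound of $\Omega((n/\log(np))^{1/3})$, using partition matroids.

\paragraph{Our Research Question.}
For matroids, Khanna, Putterman and Song~\cite{KPS} were the first to beat the exponent $1/2$, with an $\tilde O(n^{7/15})$-round algorithm. Such algorithms rely on the exchange axiom. For general independence systems, to our knowledge, neither randomized bound of~\cite{KUW} has been improved. This leaves the following question.
\begin{center}
\emph{How many rounds does a randomized algorithm need\\ to find a maximal set in an arbitrary independence system?}
\end{center}
We answer it up to a constant factor. For all $2\le p\le 2^n$,
\begin{equation}\label{eq:main}
\Rounds(n,p)=\Theta\left(\frac np+\sqrt{\frac{n}{\log p}}\right).
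\end{equation}
For $p\ge n$, the randomized complexity is therefore the square root of the deterministic one.

\subsection{Our Contributions}
\paragraph{Parallel Algorithm for Maximal Independent Sets.}
The algorithm \BS{} always returns a maximal independent set, and its expected number of rounds meets~\eqref{eq:main} (Theorem~\ref{thm:alg}). With $p=\lceil\sqrt{n\log n}\,\rceil$ it uses $O(\sqrt{n/\log n})$ rounds and $O(n)$ queries in expectation. It thus does as little work as the sequential algorithm, up to a constant factor, and no algorithm with polynomial work has asymptotically fewer rounds. Table~\ref{tab:main} gives a comparison.

\begin{table}[t]
\caption{Randomized bounds for general independence systems. The lower bounds allow any polynomial number of queries.}\label{tab:main}
\begin{center}
\begin{tabular}{|l||c|c|}
\hline
\textbf{Result} & \textbf{Rounds} & \textbf{Total queries}\\
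\hline\hline
Algorithm of~\cite{KUW} & $O(\sqrt n)$ & $O(n^{3/2})$\\
\hline
\BS{} (Theorem~\ref{thm:alg}) & $O(\sqrt{n/\log n})$ & $O(n)$\\
\hline\hline
Lower bound of~\cite{KUW} & $\Omega((n/\log n)^{1/3})$ & $\mathrm{poly}(n)$\\
\hline
Lower bound (Theorem~\ref{thm:lb}) & $\Omega(\sqrt{n/\log n})$ & $\mathrm{poly}(n)$\\
\hline
\end{tabular}
\end{center}
\end{table}

\paragraph{Matching Lower Bound.}
Every randomized algorithm needs $\Omega(\sqrt{n/\log(np)})$ rounds (Theorem~\ref{thm:lb}). In our hard instances all maximal independent sets have the same size, so the bound applies to the reduction of search to decision described above. For any fixed $\eps>0$, the instances can also be taken to be $(1+\eps)$-systems. Matroids are exactly the $1$-systems, so the speedup of~\cite{KPS} does not survive even this small relaxation.

\paragraph{Lower Bound for Parallel Sampling.}
A related problem is to sample from a distribution on $[q]^n$, given an oracle for the probabilities of partial assignments. For exact oracles, the bounds known to us are $\tilde\Omega(n^{1/3})$ rounds~\cite{AGR} and $\tilde O(\sqrt n)$ rounds~\cite{ABC}. We show that $\Omega(\sqrt{n/\log n})$ rounds are needed, with $q=O(\sqrt n)$, once the oracle may have inverse-polynomial relative error (Theorem~\ref{thm:sampling}). We do not settle the exact-oracle version of this second problem.

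\subsection{Our Techniques}
Our starting point is the \emph{block filtering} technique of Cervenjak, Gan and Wirth~\cite{CGW}. Most steps of their thresholding procedure test only a small random block of the remaining elements. The elements of the block that pass form a uniform sample of all the elements that would have passed. Progress on the block therefore reflects progress on a set that the step never computes. We apply this idea to independence queries, and it yields the term $n/p$ in~\eqref{eq:main}.

To gain the factor $\sqrt{\log p}$, we order the filtered block in about $\sqrt p$ ways and keep the longest independent prefix. A prefix of length $t$ that wins this contest lies where independent sets have become polynomially rare. An inequality of Bollob\'as and Thomason~\cite{BT} then shows that it rules out an $\Omega((\log p)/t)$ fraction of the block. The winner depends on the block, so the block is no longer an unbiased sample. We show that the bias amounts to only $O(\log p)$ elements.

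The lower bound shows that this trade-off cannot be improved. As in~\cite{KUW} and in later lower bounds on adaptivity~\cite{BS,LLV,AGR}, the instance has $r$ levels, and each level hides the next. In~\cite{KUW}, a level caps the number of elements taken from a hidden part of size $n/r$. That number fluctuates by about $\sqrt{n/r}$, which leaves room for only $r\approx n^{1/3}$ distinct caps. Our levels are instead families of exponentially many random $s$-element \emph{clauses}, and an independent set must avoid one clause from each level. Each level is the dual of a random monotone formula of the kind introduced by Talagrand~\cite{Tal} and used in property testing~\cite{BB}. It has a threshold of relative width about $\log(np)/s$, but avoiding one clause costs only $s$ elements. We can therefore take $s\approx r\log(np)$ and $rs\approx n$.

\subsection{Paper Structure}
Section~\ref{sec:related} discusses further related work, and Section~\ref{sec:prelim} gives definitions and reviews the two earlier algorithms that we build on. Section~\ref{sec:alg} presents \BS{}, and Section~\ref{sec:bp} presents its subroutine \BP{}. The lower bounds are in Sections~\ref{sec:lb} and~\ref{sec:sampling}. Section~\ref{sec:concl} concludes.

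\subsection{Additional Related Work}\label{sec:related}
\paragraph{Explicit Independence Systems.}
Faster algorithms exist when the minimal dependent sets are listed in the input. For graphs, polylogarithmic time suffices~\cite{Luby}, and Blelloch, Fineman and Shun~\cite{BFS} save work by processing short prefixes of a random order. Hypergraphs are treated in~\cite{BL,BGHS}. Our hard instances have exponentially long descriptions, so they give no lower bound for explicit hypergraphs.

\paragraph{Parallel Submodular Maximization.}
The adaptive complexity model~\cite{BS} counts rounds of queries to a submodular objective. Algorithms for matroid and more general constraints in this model~\cite{BRS,CQ} must also access the constraint. Our lower bound concerns that second cost, and it holds when the objective is simply cardinality.

\section{Preliminaries}\label{sec:prelim}
We write $S+x$ for $S\cup\{x\}$, and $\log$ for the logarithm to base $2$.

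\subsection{Independence Systems}
\begin{definition}[Eligible; blocked]
Let $S\in\I$ and $x\in\N\setminus S$. The element $x$ is \emph{eligible} for $S$ if $S+x\in\I$, and is \emph{blocked} by $S$ otherwise.
\end{definition}
An element blocked by $S$ is blocked by every independent superset of $S$. An independent set is maximal exactly when it blocks all other elements.

\begin{definition}[Pure system; $c$-system]
A system is \emph{pure} if all its maximal independent sets have the same size. It is a \emph{$c$-system} if, for every $U\subseteq\N$, the sizes of any two maximal independent subsets of $U$ differ by a factor of at most $c$.
\end{definition}

We use one classical inequality, and recall its short derivation.

\begin{lemma}[Bollob\'as and Thomason~\cite{BT}]\label{lem:bt}
Let $\J$ be an independence system on $w$ elements, and let $\sigma(t)$ be the fraction of $t$-element sets that belong to $\J$. If $0\le t<w$ and $\sigma(t)>0$, then
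\[
\frac{\sigma(t+1)}{\sigma(t)}\le\sigma(t+1)^{1/(t+1)}.
\]
\end{lemma}
\begin{proof}
Assume $\sigma(t+1)>0$, and write the number of $(t+1)$-sets in $\J$ as $\binom{x}{t+1}$ for a real $x\in[t+1,w]$. Lov\'asz's form of the Kruskal--Katona theorem~\cite[Problem 13.31]{Lov} states that these sets have at least $\binom xt$ subsets of size $t$. Hence $\sigma(t+1)/\sigma(t)\le\frac{x-t}{w-t}$. This is the smallest factor of the product $\sigma(t+1)=\prod_{i=0}^{t}\frac{x-i}{w-i}$, so it is at most their geometric mean.
\end{proof}

\subsection{An Overview of the Earlier Algorithms}
\begin{description}
\item[Random prefixes~\cite{KUW}.] Each step computes the set of all eligible elements, orders it at random, and adds the longest prefix that keeps the solution independent. Roughly, a prefix that stops after $t$ elements blocks a $1/t$ fraction of the rest. With $m$ eligible elements, the step removes about $t+m/t=\Omega(\sqrt m)$ of them.
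\item[Block filtering~\cite{CGW}.] The procedure \textsc{ThresholdBlockSeq} treats an element as eligible if its marginal value is above a threshold. An inner loop samples a block, filters it, and adds a random prefix of the survivors. An outer loop filters all remaining elements, but only once a constant fraction of them is likely to be ineligible.
\end{description}

\section{Parallel Algorithm for Maximal Independent Sets}\label{sec:alg}
In this section we prove the upper bound in~\eqref{eq:main}.

\begin{theorem}\label{thm:alg}
Let $2\le p\le2^n$. There is a randomized algorithm that, on every independence system with $n$ elements,
\begin{itemize}
\item always returns a maximal independent set,
\item makes at most $p$ queries in each round, and
\item uses $O\big(n/p+\sqrt{n/\log p}\big)$ rounds in expectation.
\end{itemize}
\end{theorem}

For $p<4096$ the sequential algorithm meets these bounds. From now on we assume $p\ge4096$ and use \BS{} (Algorithm~\ref{alg:bs}).

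\subsection{\BS{}}
\paragraph{Description of \BS{}.}
The algorithm keeps an independent set $S$ and a set $R$ of undecided elements. Each iteration samples a block $B\subseteq R$ and filters it, leaving the eligible part $V$. It then calls \BP{} (Section~\ref{sec:bp}), which spends two rounds of at most $K^2\le p$ queries to find a set $T\subseteq V$ with $S\cup T\in\I$. The set $T$ joins the solution, and the blocked elements $B\setminus V$ are discarded. Unlike the procedure of~\cite{CGW}, the loop has no separate pass that filters all of $R$. When only $O(\log p)$ elements are undecided, exhaustive search finishes the job.

\begin{algorithm}
\caption{}\label{alg:bs}
\begin{algorithmic}[1]
\Procedure{BlockSearch}{$\N,\I,p$}
\State $K\gets\lfloor\sqrt p\rfloor$, \ $h\gets\ln K$, \ $S\gets\varnothing$, \ $R\gets\N$
\While{$|R|\ge2^{14}h$}\label{line:while}
\State $b\gets\min\{K^2,\lceil\sqrt{|R|h}\,\rceil\}$
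\State $B\gets$ a uniformly random $b$-element subset of $R$
\State $V\gets\{x\in B:S+x\in\I\}$ \Comment{one round}
\State $T\gets\BP(S,V,K)$ \Comment{two rounds}
\State $S\gets S\cup T$, \ $R\gets R\setminus\big((B\setminus V)\cup T\big)$
\EndWhile
\State split $R$ into as few groups of size at most $\lfloor\log p\rfloor$ as possible
\For{each group $G$ in turn}\label{line:for}
\State query $S\cup J$ for all $J\subseteq G$ \Comment{one round}
\State add to $S$ a maximal $J\subseteq G$ with $S\cup J\in\I$
\EndFor
\State \Return $S$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\paragraph{Measuring Progress.}
Let $E\subseteq R$ be the set of undecided elements that are eligible for $S$. The algorithm does not know $E$. We follow the potential $\Phi=|R|+|E|$. If many elements of $R$ are already blocked, then the filter shrinks $R$. Otherwise \BP{} shrinks $E$, either by adding elements or by blocking them.

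\subsection{Analysis of \BS{}}
\paragraph{Progress in One Iteration.}
\begin{lemma}\label{lem:progress}
Condition on $S$ and $R$ at the start of an iteration of the Line~\ref{line:while} loop. The iteration decreases $\Phi$ by at least $b/512$ in expectation.
\end{lemma}
\begin{proof}
Write $n'=|R|$, $m=|E|$ and $w=|V|$. Since $n'\ge2^{14}h$ and $K\ge64$, we have
\begin{equation}\label{eq:b}
128h\le b\le2\sqrt{n'h}\le n'.
\end{equation}
Let $Y$ be the number of elements of $E\setminus T$ that are blocked by $S\cup T$. The set $R$ loses $(b-w)+|T|$ elements, and $E$ loses $|T|+Y$ elements. So $\Phi$ drops by at least $(b-w)+|T|+Y$, and each of these terms is non-negative.

If $m\le n'/2$, then $\Ex[b-w]=b(1-m/n')\ge b/2$, and we are done. Suppose $m>n'/2$, and condition on $w$. If $w\le b/2$, then $b-w\ge b/2$. Otherwise $64h\le w\le K^2$ by~\eqref{eq:b}, and $V=B\cap E$ is a uniformly random $w$-element subset of $E$. Theorem~\ref{thm:bp} below then gives
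\[
\Ex[|T|]\ge\frac w{256}\ge\frac b{512}
\qquad\text{or}\qquad
\Ex[Y]\ge\frac{mh}{w}\ge\frac{n'h}{2b}\ge\frac b8,
\]
where the last step uses $b^2\le4n'h$.
\end{proof}

\paragraph{Correctness and Round Complexity.}
\begin{proof}[Proof of Theorem~\ref{thm:alg}]
The set $S$ is independent throughout. An element is left out only when the current solution blocks it, so the output is maximal. No round has more than $p$ queries. The Line~\ref{line:for} loop takes at most $2^{14}$ rounds, because $h\le\lfloor\log p\rfloor$.

Each iteration of the Line~\ref{line:while} loop takes three rounds. It removes at least one element from $R$, since $T\neq\varnothing$ whenever $V\ne\varnothing$. Hence the loop terminates. Define the increasing concave function
\[
\Psi(x)=\frac{x}{K^2}+\sqrt{\frac{8x}{h}}.
\]
At the start of an iteration we have $0<\Phi\le2|R|$, so
\[
\Psi'(\Phi)=\frac1{K^2}+\sqrt{\frac{2}{\Phi h}}\ge\frac1{K^2}+\frac1{\sqrt{|R|h}}\ge\frac1b.
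\]
By concavity, a drop of $\Delta$ in $\Phi$ lowers $\Psi(\Phi)$ by at least $\Delta/b$. By Lemma~\ref{lem:progress}, each iteration therefore lowers $\Psi(\Phi)$ by at least $1/512$ in conditional expectation. The value $\Psi(\Phi)$ starts at no more than $\Psi(2n)$ and stays non-negative. So the expected number of iterations is at most $512\,\Psi(2n)=O(n/p+\sqrt{n/\log p})$.
\end{proof}

\section{Parallel Procedure for Selecting a Prefix}\label{sec:bp}
This section describes \BP{} (Algorithm~\ref{alg:bp}). The procedure sees only the filtered block $V$, but its guarantee concerns the whole set $E$ from which $V$ was drawn.

\begin{theorem}\label{thm:bp}
Let $K\ge64$ and $h=\ln K$. Let $S\in\I$, and let $E$ be a set of $m$ elements that are eligible for $S$. Let $V$ be a uniformly random $w$-element subset of $E$, where $64h\le w\le K^2$. Let $T=\BP(S,V,K)$, and let $Y$ be the number of elements of $E\setminus T$ that are blocked by $S\cup T$. Then
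\[
\Ex[|T|]\ge\frac{w}{256}\qquad\text{or}\qquad\Ex[Y]\ge\frac{mh}{w}.
\]
\end{theorem}

\paragraph{Description of \BP{}.}
The procedure draws $K$ independent orderings of $V$. Call a prefix \emph{feasible} if its union with $S$ is independent. A prefix of a feasible prefix is feasible, so the longest one can be located by a coarse search followed by a fine search. For any $V$ with $|V|\le K^2$, each search makes at most $K$ queries per ordering. The procedure thus uses two rounds of at most $K^2$ queries.

\begin{algorithm}
\caption{}\label{alg:bp}
\begin{algorithmic}[1]
\Procedure{BestPrefix}{$S,V,K$}
\For{$j=1,\dots,K$ in parallel}
\State draw a uniformly random ordering of $V$
\State test the prefixes whose lengths are positive multiples of $K$
\State $a_j\gets$ the largest feasible length found, or $0$ if there is none
\State test the prefixes of lengths $a_j+1,\dots,\min\{a_j+K-1,|V|\}$
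\State $T_j\gets$ the set of elements in the longest feasible prefix
\EndFor
\State \Return the largest $T_j$, breaking ties by the smallest index $j$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Analysis of \BP{}}
Throughout, we work under the assumptions of Theorem~\ref{thm:bp}. Let $X$ be the number of elements of $V\setminus T$ that are blocked by $S\cup T$. Put $u=\lfloor w/64\rfloor$. Since $w/64\ge h\ge1$,
\begin{equation}\label{eq:u}
\frac h2\le\frac{w}{128}\le u\le\frac w{64}.
\end{equation}

\paragraph{Blocking Inside the Block.}
We first show that a short winning prefix blocks many elements of $V$.

\begin{lemma}\label{lem:inside}
For every fixed $V$, we have $\Ex[X]\ge8h\big(\Pr[|T|<u]-e^{-\sqrt K}\big)$.
\end{lemma}
\begin{proof}
Let $\J=\{J\subseteq V:S\cup J\in\I\}$, and let $\sigma(t)$ be the fraction of $t$-element subsets of $V$ that lie in $\J$. Then $\Pr[|T_j|\ge t]=\sigma(t)$ for each $j$. Let $t_0$ be the largest $t\le w$ with $\sigma(t)>K^{-1/2}$. It exists because $\sigma(0)=1$. As the orderings are independent,
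\begin{equation}\label{eq:t0}
\Pr[|T|<t_0]\le(1-K^{-1/2})^K\le e^{-\sqrt K}.
\end{equation}

Now condition on all the lengths $|T_1|,\dots,|T_K|$. This fixes the winning index and the length $t=|T|$. Suppose that $t_0\le t<u$. By independence, the winning ordering is uniform subject to its longest feasible prefix having length exactly $t$.

For a $t$-element set $J\in\J$, let $x(J)$ be the number of elements of $V\setminus J$ blocked by $S\cup J$. An ordering has $J$ as its longest feasible prefix exactly when it begins with the elements of $J$ and continues with one of these $x(J)$ elements. So the conditional probability that $T=J$ is proportional to $x(J)$. By the Cauchy--Schwarz inequality, the conditional expectation of $X$ is
\[
\frac{\sum_Jx(J)^2}{\sum_Jx(J)}\ \ge\ \bar x,
\]
where the sums range over the $t$-element sets of $\J$, and $\bar x$ is the mean of $x(J)$ over these sets.

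Every $(t+1)$-element set of $\J$ extends exactly $t+1$ of these sets. Double counting gives
\[
\sigma(t)\binom wt(w-t-\bar x)=(t+1)\,\sigma(t+1)\binom w{t+1}=\sigma(t+1)\binom wt(w-t).
\]
It follows that
\begin{align*}
\bar x&=(w-t)\left(1-\frac{\sigma(t+1)}{\sigma(t)}\right)\\
&\ge(w-t)\left(1-\sigma(t+1)^{1/(t+1)}\right)&&\text{Lemma~\ref{lem:bt}}\\
&\ge\frac w2\left(1-e^{-h/(2u)}\right)&&\text{$\sigma(t+1)\le e^{-h/2}$ and $t+1\le u\le w/2$}\\
&\ge\frac w2\cdot\frac h{4u}&&\text{$1-e^{-z}\ge z/2$ on $[0,1]$, and \eqref{eq:u}}\\
&\ge8h.&&\text{\eqref{eq:u}}
\end{align*}
Since $X\ge0$, we obtain $\Ex[X]\ge8h\Pr[t_0\le|T|<u]$. The lemma follows from~\eqref{eq:t0}.
\end{proof}

\paragraph{From the Block to All Eligible Elements.}
For a single ordering, the unread part of $V$ is an unbiased sample of the unread part of $E$. The next lemma bounds the bias caused by picking the best of $K$ orderings.

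\begin{lemma}\label{lem:transfer}
Over the choice of both $V$ and the orderings, $\frac wm\,\Ex[Y]\ge\Ex[X]\ln2-\ln(2K)$.
\end{lemma}
\begin{proof}
Define $X_j$ and $Y_j$ in the same way as $X$ and $Y$, with $T_j$ in place of $T$. We claim that, for each $j$,
\begin{equation}\label{eq:mgf}
\Ex\big[2^{X_j}e^{-wY_j/m}\big]\le2.
\end{equation}
The $j$th ordering is a uniformly random sequence of $w$ distinct elements of $E$. Reveal it one element at a time, stopping when the prefix first becomes infeasible. If this never happens, then $X_j=0$, and the quantity inside the expectation is at most $1$.

Otherwise, condition on the $t+1$ revealed elements. They determine $T_j$ and $Y_j$, and the last of them is blocked by $S\cup T_j$. Let $D$ be the set of the other $Y_j-1$ blocked elements of $E$. The rest of $V$ is a uniformly random $(w-t-1)$-element subset of the $m-t-1$ unrevealed elements of $E$. Since $w\le m$, it contains any given $D'\subseteq D$ with probability at most $(w/m)^{|D'|}$. The number of sets $D'\subseteq D$ that it contains is $2^{X_j-1}$. So the conditional expectation of $2^{X_j-1}$ is at most
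\[
\sum_{D'\subseteq D}\left(\frac wm\right)^{|D'|}=\left(1+\frac wm\right)^{Y_j-1}\le e^{wY_j/m}.
\]
This proves~\eqref{eq:mgf}. The pair $(X,Y)$ is one of the pairs $(X_j,Y_j)$, so Jensen's inequality gives
\[
\Ex\left[X\ln2-\frac{wY}m\right]\le\ln\Ex\big[2^Xe^{-wY/m}\big]\le\ln\sum_{j=1}^K\Ex\big[2^{X_j}e^{-wY_j/m}\big]\le\ln(2K).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bp}]
If $\Pr[|T|\ge u]\ge1/2$, then $\Ex[|T|]\ge u/2\ge w/256$. Otherwise, averaging Lemma~\ref{lem:inside} over $V$ gives $\Ex[X]\ge8h(1/2-e^{-8})\ge3.5h$. By Lemma~\ref{lem:transfer} and $h\ge\ln64$,
\[
\frac wm\,\Ex[Y]\ge(3.5\ln2-1)h-\ln2\ge h.\qedhere
\]
\end{proof}

\section{Lower Bound for Maximal Independent Sets}\label{sec:lb}
We now show that \BS{} is optimal.

\begin{theorem}\label{thm:lb}
Let $0<\eps\le1$, and put
\[
\ell=\lceil\log(16np)\rceil,\qquad r=\left\lfloor\sqrt{\frac{\eps n}{8\ell}}\right\rfloor.
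\]
Suppose that a randomized algorithm makes at most $p$ queries per round, and finds a maximal independent set with probability at least $2/3$ in every pure $(1+\eps)$-system on $n$ elements. Then it needs at least $r$ rounds.
\end{theorem}

\paragraph{Description of the Hard Instance.}
Assume $r\ge1$. Put $s=2\ell r$ and $k=n-rs$, so that $rs\le\eps n/4$ and $k\ge3n/4$. A \emph{clause} is the set formed by $s$ independent uniform draws from $\N$. For $1\le i\le r$, \emph{level $i$} consists of
\[
M_i=2^{2\ell(r+i)-\ell}
\]
clauses, and all clauses of all levels are drawn independently. A set \emph{passes} level $i$ if it is disjoint from at least one clause of that level. Define
\[
\I=\{S\subseteq\N:\ |S|\le k\text{ and $S$ passes all $r$ levels}\}.
\]
This family contains $\varnothing$ and is closed under taking subsets.

A fixed set $S$ avoids a random clause with probability $(|\N\setminus S|/n)^s$. We compare $|\N\setminus S|$ with the thresholds
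\[
\theta_i=2^{-1-i/r}n\qquad(0\le i\le r),
\]
which decrease from $n/2$ to $n/4$ and satisfy $(\theta_i/n)^s=2^{-2\ell(r+i)}$.

\subsection{Analysis of the Hard Instance}
\paragraph{Sharp Thresholds.}
\begin{lemma}\label{lem:sharp}
Fix a set $S\subseteq\N$.
\begin{enumerate}
\item[(a)] If $1\le i\le r$ and $|\N\setminus S|\le\theta_i$, then $S$ passes level $i$ with probability at most $2^{-\ell}$.
\item[(b)] If $0\le i<r$ and $|\N\setminus S|\ge\theta_i$, then the probability that $S$ fails some level $j>i$ is at most $re^{-2^\ell}\le2^{-\ell}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), a union bound over the clauses gives $M_i2^{-2\ell(r+i)}=2^{-\ell}$. For (b), the set $S$ meets all clauses of level $j>i$ with probability at most $\exp(-M_j2^{-2\ell(r+i)})\le e^{-2^\ell}$. Take a union bound over $j$. The last inequality follows from $r\le2^\ell$ and from $z^2\le e^z$ for $z\ge0$.
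\end{proof}

\paragraph{Structure of the Maximal Sets.}
\begin{lemma}\label{lem:structure}
Every maximal set of $\I$ has exactly $k$ elements. With probability at least $0.99$, the family $\I$ is also a $(1+\eps)$-system.
\end{lemma}
\begin{proof}
Let $B$ be a maximal independent subset of some $U\subseteq\N$. We first show that
\begin{equation}\label{eq:big}
|B|\ge|U|-rs.
\end{equation}
Choose from each level one clause that $B$ avoids, and let $C$ be the union of these clauses. Then $|C|\le rs$, and every subset of $U\setminus C$ passes all levels. If $|B|<|U|-rs$, then $|B|<k$ and there is an element $x\in(U\setminus C)\setminus B$. The set $B+x$ is independent, which contradicts maximality. This proves~\eqref{eq:big}, and the case $U=\N$ gives the first statement.

Apply Lemma~\ref{lem:sharp}(b) with $i=0$ to all sets of size at most $n/2$. They are all independent, except with probability at most $2^nne^{-16n}<0.01$. Suppose they are. If $|U|\le n/2$, then $B=U$. If $|U|>n/2$, then~\eqref{eq:big} gives $|B|\ge(1-\eps/2)|U|\ge|U|/(1+\eps)$.
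\end{proof}

\paragraph{One Level per Round.}
\begin{lemma}\label{lem:rounds}
A deterministic algorithm with $r-1$ rounds of at most $p$ queries outputs a maximal set of $\I$ with probability at most $1/16$.
\end{lemma}
\begin{proof}
Consider a \emph{simulated run}, in which a query $S$ in round $i$ is declared independent exactly when
\[
|\N\setminus S|>\theta_i\quad\text{and}\quad S\text{ passes levels }1,\dots,i.
\]
These answers depend only on levels $1,\dots,i$. By induction, the queries of round $i$ in the simulated run depend only on levels $1,\dots,i-1$, and its output depends only on levels $1,\dots,r-1$.

Condition on levels $1,\dots,i-1$, and take a query $S$ of round $i$. It is now a fixed set, while levels $i,\dots,r$ retain their original distribution. If $|\N\setminus S|\le\theta_i$, the simulated answer can be wrong only if $S$ passes level $i$. If $|\N\setminus S|>\theta_i$, then $|S|<k$, and the answer can be wrong only if $S$ fails a level $j>i$. In both cases, Lemma~\ref{lem:sharp} bounds the probability of a wrong answer by $2^{-\ell}$.

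Next, condition on levels $1,\dots,r-1$, and let $S$ be the output of the simulated run. By Lemma~\ref{lem:structure}, it is a maximal set of $\I$ only if $|\N\setminus S|=rs\le\theta_r$ and $S$ passes level $r$. By Lemma~\ref{lem:sharp}(a), this has probability at most $2^{-\ell}$.

When no simulated answer is wrong, the real run coincides with the simulated one. So the algorithm succeeds with probability at most $((r-1)p+1)2^{-\ell}\le1/16$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
By Lemma~\ref{lem:structure}, the algorithm succeeds on the random system $\I$ with probability at least $0.99\cdot2/3>1/16$. If it used at most $r-1$ rounds, some fixing of its random bits would contradict Lemma~\ref{lem:rounds}.
\end{proof}

\paragraph{Deriving the Tight Bound.}
\begin{corollary}
For all $2\le p\le2^n$, we have $\Rounds(n,p)=\Theta\big(n/p+\sqrt{n/\log p}\big)$.
\end{corollary}
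\begin{proof}
The upper bound follows from Theorem~\ref{thm:alg} and Markov's inequality.

For the lower bound, first let the independent sets be the subsets of a uniformly random $H\subseteq\N$. The only correct output is $H$. A deterministic algorithm with $Q$ queries has at most $2^Q$ possible outputs, so it succeeds with probability at most $2^{Q-n}$. Hence $\Rounds(n,p)\ge\lceil n/p\rceil$. This suffices when $p\le\sqrt n$, because then $n/p\ge\sqrt{n/\log p}$.

When $p>\sqrt n$, we have $\ell\le8\log p$. Theorem~\ref{thm:lb} with $\eps=1$ then gives
\[
\Rounds(n,p)\ge\max\left\{1,\left\lfloor\tfrac18\sqrt{n/\log p}\right\rfloor\right\}\ge\tfrac1{16}\sqrt{n/\log p}.\qedhere
\]
\end{proof}

\section{Lower Bound for Parallel Sampling}\label{sec:sampling}
Let $\mu$ be a distribution on $[q]^n$. A \emph{pinning} $\rho$ assigns values to some $|\rho|$ of the coordinates, and $\mu(\rho)$ is the probability that a sample from $\mu$ agrees with $\rho$. An \emph{$\eta$-approximate counting oracle} may answer a query $\rho$ with any number between $(1-\eta)\mu(\rho)$ and $(1+\eta)\mu(\rho)$. Its errors are adversarial and may depend on the round. Conditional marginals are ratios of such probabilities.

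\begin{theorem}\label{thm:sampling}
Let $0<\eta\le1$ and $\ell=\lceil\ln(100np/\eta^2)\rceil$. Let $r$ be the largest integer with $64r(r+1)\ell\le n$, and let $q=16(r+1)$. Suppose that an algorithm makes at most $p$ queries per round. Suppose also that, for every $\mu$ on $[q]^n$ and every $\eta$-approximate counting oracle, it outputs a point of the support of $\mu$ with probability at least $2/3$. Then it needs at least $r$ rounds.
\end{theorem}

The theorem covers every algorithm that samples within total variation distance $1/3$. When $p$ and $1/\eta$ are polynomial in $n$, it gives $r=\Omega(\sqrt{n/\log n})$.

\paragraph{Description of the Hard Distribution.}
Assume $r\ge1$, and put
\[
\delta=e^{-\ell},\qquad\gamma=\frac q{q-1},\qquad g=4q\ell,\qquad L=\gamma^g.
\]
Then $rg\le n<(r+2)g$ and $L\ge\delta^{-4}$. For $1\le i\le r$, level $i$ now consists of $M_i=\lfloor\delta L^i\rfloor\ge\delta L^i/2$ independent uniform strings in $[q]^n$. A string $x$ \emph{avoids} a string $y$ if they differ in every coordinate. Let $\varphi_i(x)$ be $\gamma^n$ times the fraction of level-$i$ strings that $x$ avoids, so that $\Ex[\varphi_i(x)]=1$.

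We take $\mu$ proportional to $\varphi_1\cdots\varphi_r$. This product is not identically zero, because $q>r$. Let $Z_i(\rho)$ be the average of $\varphi_1\cdots\varphi_i$ over the strings that agree with $\rho$, with $Z_0(\rho)=1$. Then
\[
\mu(\rho)=q^{-|\rho|}\,\frac{Z_r(\rho)}{Z_r(\varnothing)}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:sampling}]
Two claims replace the two parts of Lemma~\ref{lem:sharp}.

\begin{claim}\label{cl:zero}
Fix levels $1,\dots,i-1$, where $1\le i\le r$, and a pinning $\rho$ with $|\rho|\ge ig$. Then $\mu(\rho)=0$ with probability at least $1-\delta$.
\end{claim}
\begin{proof}
If $\mu(\rho)>0$, then some level-$i$ string differs from $\rho$ in every pinned coordinate. This has probability at most $M_i\gamma^{-ig}\le\delta$.
\end{proof}

\begin{claim}\label{cl:conc}
Fix levels $1,\dots,i$, where $0\le i<r$, and a pinning $\rho$ with $|\rho|\le ig$. Then $|Z_r(\rho)-Z_i(\rho)|\le\frac\eta3Z_i(\rho)$ with probability at least $1-\delta$.
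\end{claim}
\begin{proof}
If $Z_i(\rho)=0$, then $Z_r(\rho)=0$. Otherwise, let $\pi$ be the distribution proportional to $\varphi_1\cdots\varphi_i$ on the strings that agree with $\rho$. The ratio $Q=Z_r(\rho)/Z_i(\rho)$ equals $\Ex_{x\sim\pi}\prod_{j>i}\varphi_j(x)$, so its mean over the remaining levels is $1$.

Suppose $x$ and $x'$ agree in exactly $a$ coordinates. Both avoid a uniform string with probability $(1-1/q)^a(1-2/q)^{n-a}\le\gamma^{a-2n}$. Distinct strings of a level are independent, so
\[
\Ex[\varphi_j(x)\varphi_j(x')]\le1+\gamma^a/M_j.
\]
Now draw $x$ and $x'$ independently from $\pi$, and let $A$ be the number of unpinned coordinates in which they agree. Then $a\le ig+A$.

The distribution $\pi$ is a mixture of product distributions, indexed by the choice of one string from each of the first $i$ levels. In every component, each unpinned coordinate is uniform on at least $q-r$ symbols. Given the components of $x$ and $x'$, the count $A$ is thus a sum of independent indicators with total mean at most $n/(q-r)\le g/8$. For $1\le d\le r$ we have $d\ln\gamma\le1$, and so $\gamma^d-1\le2d\ln\gamma$. Hence
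\[
\Ex[\gamma^{dA}]\le\exp\big((\gamma^d-1)g/8\big)\le L^{d/4}.
\]
Expanding the first product below and applying this bound to each term gives
\[
\Ex[Q^2]\le\Ex\prod_{j>i}\left(1+\frac{\gamma^AL^i}{M_j}\right)\le\prod_{j>i}\left(1+\frac2\delta L^{1/4-(j-i)}\right)\le\exp\left(\frac4\delta L^{-3/4}\right)\le e^{4\delta^2}\le1+8\delta^2.
\]
By Chebyshev's inequality, $\Pr[|Q-1|>\eta/3]\le72\delta^2/\eta^2\le\delta$.
\end{proof}

Fix the random bits of an algorithm with $r-1$ rounds. In a simulated run, answer a query $\rho$ of round $i$ with $0$ if $|\rho|>ig$, and with $q^{-|\rho|}Z_i(\rho)$ otherwise. As in Lemma~\ref{lem:rounds}, the queries of round $i$ depend only on levels $1,\dots,i-1$, and the output depends only on levels $1,\dots,r-1$.

Apply the appropriate claim to each query. Also apply Claim~\ref{cl:conc} to the empty pinning with $i=0$, and Claim~\ref{cl:zero} to the output with $i=r$. The latter is allowed because the output pins $n\ge rg$ coordinates. All these conclusions hold together except with probability $((r-1)p+2)\delta\le1/50$.

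When they hold, the output lies outside the support of $\mu$. Moreover, every simulated answer is within a factor $\frac{1+\eta/3}{1-\eta/3}\le1+\eta$ of the true value, so it is a permitted answer. Consider the oracle that gives the simulated answer whenever it is permitted, and the exact answer otherwise. Against this oracle, the algorithm succeeds with probability at most $1/50$. Averaging over the random bits, some fixed $\mu$ makes the randomized algorithm succeed with probability at most $1/50$.
\end{proof}

\section{Conclusions}\label{sec:concl}
We have determined, up to a constant factor, the number of rounds needed to find a maximal independent set with an independence oracle, for every number of queries per round. Block filtering combined with the best of many random prefixes is optimal, and levels of random clauses show why.

Two questions remain. The first is how the complexity of $(1+\eps)$-systems passes to that of matroids as $\eps$ tends to $0$; Theorem~\ref{thm:lb} gives only a lower bound. The second is whether Theorem~\ref{thm:sampling} holds for exact counting oracles. Our proof uses the permitted error to hide the later levels, and exact answers might reveal them.

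\begin{thebibliography}{99}
\bibitem{ABC} N.~Anari, C.~Baronio, C.~Chen, A.~Haqi, F.~Koehler, A.~Li, T.-D.~Vuong. Parallel sampling via autospeculation. arXiv preprint, 2025.
\bibitem{AGR} N.~Anari, R.~Gao, A.~Rubinstein. Parallel sampling via counting. STOC 2024.
\bibitem{BRS} E.~Balkanski, A.~Rubinstein, Y.~Singer. An optimal approximation for submodular maximization under a matroid constraint in the adaptive complexity model. STOC 2019.
\bibitem{BS} E.~Balkanski, Y.~Singer. The adaptive complexity of maximizing a submodular function. STOC 2018.
\bibitem{BL} P.~Beame, M.~Luby. Parallel search for maximal independence given minimal dependence. SODA 1990.
\bibitem{BB} A.~Belovs, E.~Blais. A polynomial lower bound for testing monotonicity. STOC 2016.
\bibitem{BGHS} I.~O.~Bercea, N.~Goyal, D.~G.~Harris, A.~Srinivasan. On computing maximal independent sets of hypergraphs in parallel. SPAA 2014.
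\bibitem{BFS} G.~E.~Blelloch, J.~T.~Fineman, J.~Shun. Greedy sequential maximal independent set and matching are parallel on average. SPAA 2012.
\bibitem{BT} B.~Bollob\'as, A.~Thomason. Threshold functions. \emph{Combinatorica} 7, 1987.
\bibitem{CGW} P.~Cervenjak, J.~Gan, A.~Wirth. Fast parallel algorithms for submodular $p$-superseparable maximization. arXiv preprint, November 2023.
\bibitem{CQ} C.~Chekuri, K.~Quanrud. Parallelizing greedy for submodular set function maximization in matroids and beyond. STOC 2019. arXiv:1811.12568.
\bibitem{CDK} Y.~Chen, T.~Dey, A.~Kuhnle. Best of both worlds: practical and theoretically optimal submodular maximization in parallel. NeurIPS 2021.
\bibitem{KUW} R.~M.~Karp, E.~Upfal, A.~Wigderson. The complexity of parallel search. \emph{Journal of Computer and System Sciences} 36, 1988. Preliminary versions in STOC 1985 and FOCS 1985.
\bibitem{KPS} S.~Khanna, A.~Putterman, J.~Song. On the parallel complexity of finding a matroid basis. FOCS 2025.
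\bibitem{LLV} W.~Li, P.~Liu, J.~Vondr\'ak. A polynomial lower bound on adaptive complexity of submodular maximization. STOC 2020. arXiv:2002.09130.
\bibitem{Lov} L.~Lov\'asz. \emph{Combinatorial Problems and Exercises}. North-Holland, 1979.
\bibitem{Luby} M.~Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM Journal on Computing} 15, 1986.
\bibitem{Tal} M.~Talagrand. How much are increasing sets positively correlated? \emph{Combinatorica} 16, 1996.
\end{thebibliography}

\end{document}
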